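\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\rk}{rk}

\newtheorem*{main}{Main Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{cond}[theo]{Condition}
\newtheorem{rem}[theo]{Remark}

\title{Infinitely many closed Reeb orbits on boundaries of\\ subcritical Stein domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a nondegenerate Reeb flow on the boundary of a $2n$--dimensional subcritical Stein domain with vanishing first Chern class, and assume that it has no contractible closed orbit of index $n-2$. We show that the flow has infinitely many simple closed orbits, unless the manifold is simply connected and the flow has exactly as many good closed orbits in each degree as contact homology requires. The proof uses a Smith inequality for the rank of multiplication by a Floer class.
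\end{abstract}

\section{Introduction}\label{intro}

Let $(M,\xi)$ be a closed connected contact manifold of dimension $2n-1$. Each contact form $\alpha$ with kernel $\xi$ has a \emph{Reeb vector field} $R_\alpha$, which spans $\ker d\alpha$ and is normalized by $\alpha(R_\alpha)=1$. A closed orbit of $R_\alpha$ is \emph{simple} if it is traversed once. The form is \emph{nondegenerate} if no closed orbit, simple or not, has $1$ as an eigenvalue of its linearized return map. An irrational ellipsoid in $\C^n$ carries only $n$ simple closed orbits, but such finiteness is expected to be exceptional, both among forms and among manifolds.

In dimension three this is known. A nondegenerate form has infinitely many simple closed orbits unless $M$ is a sphere or a lens space and there are exactly two (\cite{CHP}, \cite{CDR}). In higher dimensions there are infinitely many when the Betti numbers of symplectic or contact homology are unbounded (\cite{Mc}, \cite{HM}) and, under index assumptions, on many prequantization bundles over aspherical manifolds \cite{GGM}.

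When the Betti numbers are bounded, one expects an analogue of the Hofer--Zehnder conjecture for Hamiltonian maps (see \cite{Sh}): a closed orbit which is not required by homology should force infinitely many. Abreu and Macarini \cite{AM} conjecture that if a form has finitely many simple closed orbits, then all Conley--Zehnder indices have the same parity and $M$ is a prequantization of an orbifold. \c{C}ineli, Ginzburg and G\"urel \cite{CGG1} proved a statement of Hofer--Zehnder type on the standard sphere for \emph{dynamically convex} forms, that is, forms whose indices are all at least $n+1$; see also \cite{CGG2} and \cite{CGG3}.

Here we consider the boundary $M$ of a \emph{subcritical} Stein domain $W$, a Stein domain of real dimension $2n$ whose handles all have index less than $n$. We assume $c_1(\xi)=0$. By \cite{Y} and \cite{BO2}, the contact homology of $M$ in Conley--Zehnder degree $j$ has dimension
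\begin{equation}\label{hj}
h_j=\sum_{i\ge 0}b_{n+1-j+2i}(W),
\end{equation}
where $b_k$ is the $k$th rational Betti number. These numbers are bounded, so the results of \cite{Mc} and \cite{HM} do not apply. They also show that $M$ has no dynamically convex form unless $W$ is rationally acyclic. The multiplicity results available for these manifolds, such as those of \cite{AGKM} and \cite{AM}, are finite lower bounds. We prove the following. (Good orbits are defined in Section~\ref{floer}; simple orbits are always good.)

\begin{main}
Let $(M,\xi)$ be the boundary of a subcritical Stein domain $W$ of dimension $2n\ge4$, with $c_1(\xi)=0$. Let $\alpha$ be a nondegenerate contact form for $\xi$ with no good contractible closed orbit of index $n-2$. Then $\alpha$ has infinitely many simple closed orbits, unless both of the following hold.
\begin{enumerate}
\item[\rm(i)] $M$ is simply connected.
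\item[\rm(ii)] For every $j$ there are exactly $h_j$ good closed orbits of index $j$, and there are none when $j\equiv n \pmod 2$.
\end{enumerate}
\end{main}

For example, every such form on $S^1\times S^{2n-2}$ has infinitely many simple closed orbits. By passing to a finite cover we get a similar statement for connected sums such as $\R P^{2n-1}\#\R P^{2n-1}$ (Corollary~\ref{sums}). In dimension five the hypothesis excludes only contractible orbits of degree $1$, which is the usual requirement for the differential of cylindrical contact homology to square to zero.

Parts (i) and (ii) are statements of Conley type and of Hofer--Zehnder type respectively, and (ii) gives the parity assertion of the Abreu--Macarini conjecture for the good orbits of these forms. The index hypothesis can be traded for others (Theorem~\ref{general}). We do not know how to drop it altogether, nor how to treat degenerate forms, and the conjecture remains open in that generality.

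The reason behind the Main Theorem is as follows. If there are finitely many simple orbits, the index hypothesis produces an elliptic orbit with iterates whose rotation angles are all small and positive. We show that such an iterate carries a Floer class which is invertible up to a small error in action. Multiplication by this class compares Floer homology at a large slope with the cohomology of $W$, and this leaves no room for superfluous orbits. The use of slopes at which Floer homology has maximal dimension is taken from \cite{CGG1}. There this dimension is computed from the degrees, which dynamical convexity makes possible. Here it is computed by means of a rank inequality (Proposition~\ref{rank}) and a minimality argument.

Section~\ref{floer} fixes notation and recalls Floer homology. In Section~\ref{local} we compute the leading term of a product of classes carried by an elliptic orbit. Section~\ref{smith} contains the $\Z_p$--equivariant arguments. The elliptic orbit is found in Section~\ref{dynamics}, and the invertible class in Section~\ref{rigid}. In Section~\ref{find} we count orbits and determine the fundamental group.

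\section{Filtered symplectic homology}\label{floer}

Since $W$ is subcritical, the pair $(W,M)$ is $n$--connected. Hence $\pi_1(M)=\pi_1(W)$ and $c_1(W)=0$. We fix a trivialization of the canonical bundle of $W$, so that every closed orbit $x$ has a Conley--Zehnder index $\mu(x)$. For contractible orbits it does not depend on the trivialization. We identify the end of the completion of $W$ with $([1,\infty)\times M,\,d(r\alpha))$. The following is assumed until the end of Section~\ref{rigid}.

\begin{cond}\label{finite}
The form $\alpha$ is nondegenerate and has a finite number $N$ of simple closed orbits.
\end{cond}

We write $a_0$ for the smallest period. Let $x$ be a closed orbit of period $a$, and let $2e\le 2n-2$ be the number of eigenvalues of its linearized return map on the unit circle. These can be written as $\exp(\pm2\pi i\theta_1),\dots,\exp(\pm2\pi i\theta_e)$, with $\theta_\nu\in(0,1)$ irrational, in such a way that
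\begin{equation}\label{iteration}
\mu(x^k)=k\mu_0+\sum_{\nu=1}^{e}\bigl(2\lfloor k\theta_\nu\rfloor+1\bigr)
\end{equation}
for some integer $\mu_0$ and all $k\geq1$ (see \cite{L}). For $k<0$ we let $x^k$ be $x^{|k|}$ traversed backwards. It has period $ka$ and index $-\mu(x^{|k|})$, so \eqref{iteration} holds for all $k\ne0$. The \emph{mean index} $\hat\mu(x)=\mu_0+2\sum\theta_\nu$ satisfies
\begin{equation}\label{mean}
|\mu(x^k)-k\hat\mu(x)|<n-1 .
\end{equation}

A closed orbit is \emph{bad} if it is an even iterate of a simple orbit with an odd number of eigenvalues in $(-1,0)$, and \emph{good} otherwise. Let $m_j$ be the number of good contractible closed orbits of positive period and index $j$. By \eqref{mean}, for $j\ge n-1$ only orbits of positive mean index contribute to $m_j$, and $m_j$ is finite.

The symplectic homology of $W$ vanishes over $\Z$ \cite{C}. It follows that the contractible part of positive $S^1$--equivariant symplectic homology is
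\begin{equation}\label{HC}
SH_j^{+,S^1}(W;\Q)\cong\bigoplus_{i\ge0}H^{n+1-j+2i}(W;\Q).
\end{equation}
This formula is due to Yau \cite{Y} for cylindrical contact homology and to Bourgeois and Oancea \cite{BO2} in the present form. The left side is the homology of a complex generated by the good contractible orbits and graded by $\mu$ \cite{GG}. If $r_j$ is the rank of its differential from degree $j+1$ to degree $j$, then
\begin{equation}\label{morse}
m_j=h_j+r_j+r_{j-1}.
\end{equation}
From \eqref{hj} we also have
\begin{equation}\label{hsteps}
h_{n+1}=h_{n-1}+1,\qquad h_{j+2}=h_j\quad\text{for } j\ge n .
\end{equation}

Now fix an odd prime $p$. For $t\in\R$ let $F(t)$ and $F(t^-)$ be the Floer homologies over $\F_p$ of Hamiltonians which are linear in $r$ at infinity, with slopes $t+\delta$ and $t-\delta$ respectively. Here $\delta>0$ is small; the choice does not matter because the set of periods is discrete. These spaces are finite dimensional and graded. They split according to free homotopy classes, and $F^0(t)$ denotes the contractible summand. We use the following standard properties (see \cite{BO1}, \cite{BO2}, \cite{CO}, \cite{R}).

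\begin{enumerate}
\item[(F1)] The pair-of-pants product $F(s)\otimes F(t)\to F(s+t)$ has degree $-n$. It is associative, and commutative up to sign. As a ring $F_*(0)=H^{n-*}(W;\F_p)$. For $s\ge0$, the continuation map $F(t)\to F(t+s)$ is multiplication by the image of $1$ in $F(s)$. For $t\ge0$ it is an isomorphism if $(t,t+s]$ contains no period.

\item[(F2)] For $t\neq0$ there is an exact sequence
\[
\cdots\to F_j(t^-)\to F_j(t)\xrightarrow{\ \sigma\ }G_j(t)\to F_{j-1}(t^-)\to\cdots .
\]
The space $G(t)$ has a basis consisting of two elements $\check y$, $\hat y$, of degrees $\mu(y)$ and $\mu(y)+1$, for each good orbit $y$ of period $t$.

\item[(F3)] Rotation of loops gives an operator $\Delta$ of degree $1$ on all terms of this sequence, which commutes up to sign with the maps. If $y$ covers a simple orbit $m$ times, then $\Delta\check y=\pm m\hat y$ and $\Delta\hat y=0$.

\item[(F4)] $F(-t)$ is dual to $F(t^-)$, compatibly with $\Delta$.
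\end{enumerate}

Since integral symplectic homology vanishes, there is a constant $C>0$, independent of $p$, such that $1$ maps to zero in $F(C)$.

\begin{lem}\label{depth}
For $t\ge0$ we have $\dim F_j(t)\le\sum_{t<s\le t+C}\dim G_{j+1}(s)$, and for $t>C$ we have $\dim F_j(t)\le\sum_{t-C<s\le t}\dim G_j(s)$. The same holds for the contractible summands. In particular
\[
D:=\max_{t\ge0}\dim F(t)
\]
is finite.
\end{lem}

\begin{proof}
By (F1) the continuation maps $F(t-C)\to F(t)$ and $F(t)\to F(t+C)$ are zero. By (F2) the two sums bound the kernel of the second map and the cokernel of the first. By Condition~\ref{finite}, the number of orbits with period in an interval of length $C$ is uniformly bounded.
\end{proof}

This bound on $D$ appears in \cite{CGG1} and \cite{CGG2}. The number $D$ may depend on $p$.

\section{Products along an elliptic orbit}\label{local}

We write $\{\,\cdot\,\}$ for the fractional part of a real number. Let $x$ be a closed orbit of period $a$ which is \emph{elliptic}, meaning that $e=n-1$. All its iterates are good. For $k\ne0$ put
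\[
\|k\|=\max_{1\le\nu\le n-1}\{k\theta_\nu\}\in(0,1).
\]
Note that $\|k\|$ and $\|{-k}\|$ are never both small.

\begin{defn}
The elliptic orbit $x$ is \emph{definite} if $\inf_{k\neq0}\|k\|=0$. For $k\ne0$, a \emph{$k$--class} is an element $c\in F(ka)$ of degree $\mu(x^k)+1$ such that the coefficient of $\hat x^k$ in $\sigma(c)$ is nonzero.
\end{defn}

Here $\hat x^k$ is the upper generator belonging to the orbit $x^k$. An elliptic orbit is definite, for instance, if $1,\theta_1,\dots,\theta_{n-1}$ are linearly independent over $\Q$.

The next lemma is a version, for Reeb orbits and iterates of either sign, of the computation of zero-energy pairs of pants in \cite{CGG0}.

\begin{lem}\label{product}
Suppose that $k,l\neq0$ and $\{k\theta_\nu\}+\{l\theta_\nu\}<1$ for all $\nu$. Then the product of a $k$--class and an $l$--class is a $(k+l)$--class.
\end{lem}

\begin{proof}
The hypothesis implies $k+l\ne0$ and, by \eqref{iteration},
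\begin{equation}\label{additive}
\mu(x^{k+l})=\mu(x^k)+\mu(x^l)-(n-1).
\end{equation}
So the product has the right degree. We compute its leading term with autonomous Hamiltonians, in the Morse--Bott description of the Floer complex \cite{BO1}.

Let $f$ be a function which is $C^2$--small and Morse on $W$, is a convex function of $r$ for $r\ge1$, and has slope $1$ for $r\ge2$. Fix a function $g_0$ on $\R$ which vanishes on $(-\infty,-1]$, has slope $2$ on $[1,\infty)$, and satisfies $g_0''>0$ on $(-1,1)$ and $g_0'(0)=1$. Let $g=g_0(r-r_0)$ with $r_0$ large. For $s\neq0$ and small $\delta>0$ put
\[
H_{s,\delta}=(s-\delta)f+\delta g .
\]
This Hamiltonian computes $F(s)$. Its $1$--periodic orbits are of two kinds. Those in $\{r\le2\}$ have action bounded independently of $r_0$. The others are the Reeb orbits of period $s$, placed at $r=r_0$. They all have the same action $rH'-H$, which is $\delta r_0+O(1)$. For large $r_0$ the orbits of the first kind span a subcomplex computing $F(s^-)$, and the projection to the quotient induces $\sigma$.

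Let $s=ka$ and $t=la$. Then $H_{s,\delta}+H_{t,\delta}=H_{s+t,2\delta}$. On the pair of pants choose closed $1$--forms $\beta_1$ and $\beta_2$, standard on the ends, whose periods at the two inputs are $(s-\delta,t-\delta)$ and $(\delta,\delta)$ respectively. We define the product by the equation
\[
(dv-X_f\otimes\beta_1-X_g\otimes\beta_2)^{0,1}=0 .
\]
Since $f$ and $g$ Poisson commute and the $\beta_i$ are closed, the energy of a solution is the sum of the input actions minus the output action. Suppose that the output lies at $r=r_0$. Its action is $2\delta r_0+O(1)$, so both inputs lie at $r=r_0$. The energy is then zero. Consequently $v$ lies in $\{r=r_0\}$ and
\[
dv=R_\alpha\otimes(\beta_1+\beta_2).
\]
In particular all three ends cover the same simple orbit, and no nontrivial Floer cylinder can be attached to $v$. The small perturbations in $\{r\le2\}$ which are needed to make the remaining solutions regular do not affect this conclusion, by compactness.

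The solutions with output $x^{k+l}$ therefore have inputs $x^k$ and $x^l$. They form a circle $Z$, parametrized by the value of $v$ at one point. Each of the three evaluation maps from $Z$ to a circle of parametrized orbits is a diffeomorphism. By \eqref{additive} the expected dimension of $Z$ is
\[
(\mu(x^k)+1)+(\mu(x^l)+1)-n-\mu(x^{k+l})=1 .
\]

We check that $Z$ is regular. The linearized flows of $f$ and $g$ define a flat symplectic connection $\nabla$ on the pullback of the tangent bundle by $v\in Z$. The linearized equation is $(\nabla\eta)^{0,1}=0$, for sections $\eta$ which converge exponentially at each end to a constant multiple of $R_\alpha$. For a solution, $\int|\nabla\eta|^2$ is a constant multiple of $\int d\,\omega(\eta,\nabla\eta)$. This vanishes by Stokes' theorem, since $\eta$ is bounded and $\nabla\eta$ decays. Thus $\eta$ is parallel, and so it is a constant multiple of $R_\alpha$. The kernel has dimension $1$, which equals the index, and the linearized operator is onto.

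The generator $\hat y$ corresponds to the fundamental class of the circle of parametrizations of $y$. Hence exactly one point of $Z$ contributes to the coefficient of $\hat x^{k+l}$ in $\hat x^k\cdot\hat x^l$, and this coefficient is $\pm1$. Pairs involving $\check x^k$ or $\check x^l$ do not contribute to $\hat x^{k+l}$, for degree reasons.
\end{proof}

\section{Saturated slopes}\label{smith}

Let $\cR=H^*(\Z_p;\F_p)$. It is the tensor product of $\F_p[u]$, where $u$ has degree two, with an exterior algebra on one generator of degree one. Let $\mathfrak m\subset\cR$ be the ideal of elements of positive degree. Note that $\cR$ has rank $2$ over $\F_p[u]$.

Choose Floer data parametrized by $S^\infty$, equivariantly for the free action of $\Z_p$ on $S^\infty$ and its action on loops by rotation. The resulting Morse--Floer complex is a complex of $\Z_p$--modules whose homology is $F(t)$. Its group hypercohomology is the equivariant Floer group $E(t)$ of \cite{Se} and \cite{SZ}. This is a graded $\cR$--module, with a restriction map $\pi\colon E(t)\to F(t)$. Since the action extends to the circle, there is a spectral sequence of $\cR$--modules
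\begin{equation}\label{ss}
F(t)\otimes\cR\ \Longrightarrow\ E(t)
\end{equation}
whose first differential is $u\Delta$, up to sign.

Let $S_1$ be the Riemann sphere with an output at $\infty$ and inputs at the $p$th roots of unity. The group $\Z_p$ acts on it by rotation. Inserting the same homogeneous class at all inputs defines the equivariant $p$th power $P\colon F(t)\to E(pt)$. We quote the following theorem of Shelukhin and Zhao \cite{SZ}, which is due to Seidel \cite{Se} for $p=2$.

\begin{theo}\label{localization}
For $t>0$, the map $P$ sends every homogeneous basis of $F(t)$ to a basis of $u^{-1}E(pt)$ over $u^{-1}\cR$.
\end{theo}

Comparing ranks over $\F_p[u]$ in \eqref{ss} gives the Smith inequality
\begin{equation}\label{smithineq}
\dim F(pt)\ge\dim F(t).
\end{equation}

\begin{defn}
A number $t>0$ is \emph{saturated} if $\dim F(t/p)=D$. A \emph{window} is an open interval of saturated numbers.
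\end{defn}

\begin{lem}\label{windows}
If $t$ is saturated, then so is $pt$. Moreover $\dim F(t)=D$, the module $E(t)$ is free over $\cR$, the map $\pi$ induces an isomorphism $E(t)/\mathfrak mE(t)\cong F(t)$, and $\Delta=0$ on $F(t)$. There are arbitrarily long windows.
\end{lem}

\begin{proof}
By \eqref{smithineq} and the definition of $D$ we have $\dim F(t)=D$, so $pt$ is saturated. Both sides of \eqref{ss} have rank $2D$ over $\F_p[u]$, and the left side is free. The first nonzero differential would lower the rank. So all differentials vanish, which gives the statements on $E(t)$ and $\Delta$. Finally, $\dim F=D$ on some open interval $I\subset(0,\infty)$, and $p^iI$ is a window for every $i\ge1$.
\end{proof}

\begin{lem}\label{forward}
Suppose that $|t|$ lies in a window.

{\rm(i)} If $y$ is a good orbit of period $t$ whose multiplicity is prime to $p$, then $\hat y$ is in the image of $\sigma$.

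{\rm(ii)} Suppose that all good orbits $y$ of period $t$ in some free homotopy class have multiplicity prime to $p$. Then in this class the image of $\sigma$ is spanned by the $\hat y$, and
\[
\dim F_j(t)-\dim F_j(t^-)=\#\{y:\mu(y)=j-1\}-\#\{y:\mu(y)=j+1\}.
\]
\end{lem}

\begin{proof}
By Lemma~\ref{windows}, together with (F4) if $t<0$, the operator $\Delta$ vanishes on $F(t)$ and on $F(t^-)$. By exactness, the image of $\sigma$ contains the image of $\Delta$ on $G(t)$ and is contained in its kernel. Both statements now follow from (F2) and (F3).
\end{proof}

Multiplication by a Floer class need not lift to the equivariant groups, but multiplication by its $p$th power does. The operation below is the Floer analogue of the one introduced for quantum cohomology by Seidel and Wilkins \cite{SW}.

\begin{lem}\label{Q}
For homogeneous $c\in F(s)$ there is an $\cR$--linear map $Q_c\colon E(pt)\to E(pt+ps)$ such that
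\[
\pi Q_c(w)=\pm c^p\,\pi(w),\qquad Q_cP(v)=\pm P(cv)
\]
for all homogeneous $w\in E(pt)$ and $v\in F(t)$.
\end{lem}

\begin{proof}
Let $S_2$ be $S_1$ with one more input, at $0$. Choose a $\Z_p$--invariant closed $1$--form $\beta$ on $S_2$ with period $s+\delta$ at each root of unity and $p(t+\delta)$ at $0$. Choose Floer data on $S_2$ which depend equivariantly on a point of $S^\infty$ and whose Hamiltonian term is $r\otimes\beta$ at infinity. At the roots of unity we use the same fixed data, and at $0$ and $\infty$ the data defining the equivariant groups. The maximum principle holds because $\beta$ is closed, and there is no bubbling by exactness. Generic data are regular because $\Z_p$ acts freely on $S^\infty$. Counting solutions coupled with gradient lines in $S^\infty$, as in \cite{SZ}, gives an equivariant chain map. We insert at the roots of unity the $p$th tensor power of a cycle representing $c$. This tensor is invariant since $p$ is odd. The result is an equivariant chain map between the two Morse--Floer complexes, and $Q_c$ is the induced map.

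If the group action is forgotten, $S_2$ defines the product of its $p+1$ inputs. This is the first formula. The composition $Q_cP$ is defined by gluing $S_1$ to the input $0$ of $S_2$. The glued surface is a sphere with $c$ inserted at the roots of unity $\zeta$ and $v$ inserted at the points $\lambda\zeta$, for a small $\lambda>0$. Letting $\lambda$ run through $(0,1)$ gives a family of surfaces with $\Z_p$--action. As $\lambda\to1$ it degenerates to $S_1$ with a copy of the same pair of pants attached at each input, and this configuration defines $P(cv)$. The family gives an equivariant chain homotopy, which proves the second formula.
\end{proof}

\begin{prop}\label{rank}
Let $c\in F(s)$ be homogeneous, and suppose that $t$ and $t'=t+s$ are saturated. Then for every power $q$ of $p$,
\[
\rk\bigl(c^q\colon F(qt)\to F(qt')\bigr)\le\rk\bigl(c\colon F(t)\to F(t')\bigr).
\]
\end{prop}

\begin{proof}
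By Lemma~\ref{windows} and induction we may assume $q=p$. Call the two ranks $\rho'$ and $\rho$, in the order displayed.

The map $Q_c\colon E(pt)\to E(pt')$ is a map of free graded $\cR$--modules. By Lemmas~\ref{windows} and \ref{Q}, its reduction modulo $\mathfrak m$ has rank $\rho'$. So its image contains $\rho'$ elements which are part of a basis, and the rank of the image over $\F_p[u]$ is at least $2\rho'$.

Now choose a homogeneous basis $(v_i)$ of $F(t)$ which contains a basis of the kernel of $c$. By Theorem~\ref{localization} and Lemma~\ref{Q}, after $u$ is inverted the image of $Q_c$ is generated by the elements $P(cv_i)$. At most $\rho$ of these are nonzero. So the rank of the image over $\F_p[u]$ is at most $2\rho$.
\end{proof}

\section{Reeb dynamics near a recurrence time}\label{dynamics}

We now look for a definite orbit. Near a suitable large time the indices of the closed orbits repeat those of the short orbits, up to a shift. This is the recurrence used in \cite{LZ}, \cite{GG} and \cite{CGG1}. We place such a time inside a window.

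\begin{prop}\label{count}
We have $m_{j+1}=m_{j-1}$ for all $j>n$. If $m_{n+1}\ne m_{n-1}$, then $\alpha$ has a definite orbit.
\end{prop}

\begin{proof}
For each simple orbit of finite order in $\pi_1(M)$ take its shortest contractible iterate. Denote these orbits by $x_i$, their periods by $a_i$ and their rotation numbers by $\theta_{i\nu}$. Every contractible closed orbit is an iterate of exactly one $x_i$. We call $\kappa_i=\hat\mu(x_i)/a_i$ the \emph{ratio} of $x_i$ and of its iterates. Let $m_j^\kappa$ be the contribution to $m_j$ of the orbits of ratio $\kappa$.

Fix $j\ge n$. Choose $L>0$ so that every contractible orbit of positive period, positive ratio and index at most $j+1$ has period at most $L$. Choose an integer $l_0>2+(L+C)/a_0$. Then choose an odd prime $p>l_0$ which does not divide the multiplicity of any $x_i$.

Let $\epsilon>0$ be small. Consider the numbers $T$ for which there are integers $k_i\in2p\Z$ with
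\[
|k_ia_i-T|<\epsilon,\qquad \operatorname{dist}(k_i\theta_{i\nu},\Z)<\epsilon\qquad\text{for all }i,\nu .
\]
They include all $T$ for which the numbers $T/(2pa_i)$ and $T\theta_{i\nu}/a_i$ are close enough to integers. By recurrence of linear flows on a torus, they form a set with bounded gaps. By Lemma~\ref{windows} we can therefore take $T$ arbitrarily large and such that $[T',T'+L]$ lies in a window, where $T'=T+a_0/2$.

The contractible orbits with period in $(T'-C,\,T'+L+C]$ have the form $x_i^{k_i+l}$ with $|l|\le l_0$. The period exceeds $T'$ exactly when $l\ge1$. Let $d_i$ be the integer nearest to $k_i\hat\mu(x_i)$. For small $\epsilon$, formula \eqref{iteration} gives
\begin{equation}\label{shift}
\mu(x_i^{k_i+l})=d_i+\mu(x_i^l)\quad(0<|l|\le l_0),\qquad \mu(x_i^{k_i})\le d_i+n-1 .
\end{equation}
Equality holds in the last relation only if $x_i$ is elliptic and $\{k_i\theta_{i\nu}\}<\epsilon$ for all $\nu$. Since $k_i$ is even, $x_i^{k_i+l}$ is good if and only if $x_i^l$ is. For $1\le l\le l_0$ its multiplicity is prime to $p$.

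We have $d_i=\kappa_iT+O(\epsilon)$. Fix a ratio $\kappa>0$. Then all $x_i$ of ratio $\kappa$ have the same value $d_i=d$. For large $T$, the orbits of other ratios with period in the above range have index far from $d$, and they play no part in the degrees considered below.

An orbit $x_i^{k_i+l}$ of ratio $\kappa$ with period in $(T'+L,\,T'+L+C]$ has $la_i>L$. So its index exceeds $d+j+1$. By Lemma~\ref{depth}, $F^0_{d+j}(T'+L)=0$. Summing the formula of Lemma~\ref{forward}(ii) over the periods in $(T',T'+L]$, and using \eqref{shift} and the choice of $L$, we obtain
\begin{equation}\label{difference}
\dim F^0_{d+j}(T')=m^\kappa_{j+1}-m^\kappa_{j-1}.
\end{equation}

Next consider the orbits $x_i^{k_i+l}$ of ratio $\kappa$ with period in $(T'-C,T']$. If $l<0$, the index is at most $d+n-2$, by \eqref{mean} and \eqref{shift}. If $l=0$, it is at most $d+n-1$. So the corresponding generators have degree at most $d+n$, with equality only for $\hat x_i^{k_i}$ where $x_i$ is elliptic and $\{k_i\theta_{i\nu}\}<\epsilon$ for all $\nu$. By Lemma~\ref{depth} the left side of \eqref{difference} vanishes if $j>n$. If $j=n$, it vanishes unless there is such an $x_i$.

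Summing \eqref{difference} over $\kappa>0$ proves the first statement. If $m_{n+1}\ne m_{n-1}$, then such an $x_i$ exists for every small $\epsilon$. There are finitely many $x_i$, so one of them is definite.
\end{proof}

\begin{cor}\label{definite}
If $m_{n-2}=h_{n-2}$ or $m_{n-1}=h_{n-1}$, then $\alpha$ has a definite orbit.
\end{cor}

\begin{proof}
In either case $r_{n-2}=0$, by \eqref{morse}. For $j\ge n$ we have $m_{j+2}=m_j$ and $h_{j+2}=h_j$, and hence
\[
r_{j+2}-r_j=-(r_{j+1}-r_{j-1}).
\]
Put $\gamma=r_{n+1}-r_{n-1}$. Then $r_{n-1+2i}=r_{n-1}+i\gamma$ and $r_{n+2i}=r_n-i\gamma$ for all $i\ge0$. Ranks are nonnegative, so $\gamma=0$. Now \eqref{morse} and \eqref{hsteps} give
\[
m_{n+1}-m_{n-1}=1+r_n-r_{n-2}\ge1,
\]
and Proposition~\ref{count} applies.
\end{proof}

\section{$\dim F(t)=\dim H^*(W)$}\label{rigid}

\begin{theo}\label{dimension}
Assume Condition~\ref{finite}, and suppose that $\alpha$ has a definite orbit. Then for all sufficiently large primes $p$ and all $t\ge0$,
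\[
\dim F(t)=\dim H^*(W;\F_p).
\]
\end{theo}

Let $x$ be the definite orbit and $a$ its period. Let $\theta=(\theta_1,\dots,\theta_{n-1})$, and let $\Gamma$ be the closure of $\Z\theta$ in $\R^{n-1}/\Z^{n-1}$. We fix an odd prime $p$ which divides neither the multiplicity of $x$ nor the number of components of $\Gamma$.

\begin{lem}\label{supply}
For every $\epsilon>0$, the set $K_\epsilon=\{k\in\Z: p\nmid k,\ \|k\|<\epsilon\}$ meets every sufficiently long interval of $\Z$. If $k\in K_\epsilon$ and $|k|a$ lies in a window, then a $k$--class exists.
\end{lem}

\begin{proof}
Multiplication by $p$ maps $\Gamma$ onto itself, so translation by $p\theta$ is minimal on $\Gamma$. The open subset $\Gamma\cap(0,\epsilon)^{n-1}$ is not empty, because $x$ is definite. So the points $(1+pi)\theta$, $i\in\Z$, visit it with bounded gaps. The second statement follows from Lemma~\ref{forward}(i).
\end{proof}

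In particular there are $k$--classes with $\|k\|$ arbitrarily small, for both signs of $k$.

\begin{proof}[Proof of Theorem~\ref{dimension}]
For a Floer class $c$ put $\rho(c)=\dim\bigl(c\cdot F(0)\bigr)$. Multiplying $c$ by another class does not increase $\rho$. The minimum of $\rho$ over all $k$--classes with $\|k\|<\epsilon$ is an integer between $1$ and $\dim F(0)$, and it can only increase as $\epsilon$ decreases. So there are $\epsilon_0\in(0,1)$ and $\rho_0$ such that this minimum equals $\rho_0$ for all $\epsilon\le\epsilon_0$.

\medskip\noindent
\emph{Step 1: choice of three classes.} Choose a positive integer $l\in K_{\epsilon_0/2}$, and put $\eta=\min_\nu\{l\theta_\nu\}>0$. Choose a power $q>1$ of $p$ so large that
\begin{equation}\label{tau}
\tau:=\frac{la}{q}<\frac{a_0}{N+1}.
\end{equation}
For $0\le s<a_0$ we identify $F(s)$ with $F(0)$ by continuation.

By Lemmas~\ref{windows} and \ref{supply} there is $k>0$ such that $-k\in K_{\eta/q}$ and $[ka,ka+a_0]$ lies in a window. Let $b\in F(-ka)$ be a $(-k)$--class, and put $t=ka+\tau$.

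The number $qt=(qk+l)a$ lies in a window, and $p\nmid qk+l$. By Lemma~\ref{forward}(i) there is a $(qk+l)$--class $w\in F(qt)$. By the choice of $k$,
\begin{equation}\label{angles}
\{(qk+l)\theta_\nu\}=\{l\theta_\nu\}-q\{-k\theta_\nu\}\qquad\text{for all }\nu .
\end{equation}

Next take a $k_0$--class $c_0$ with $\|k_0\|<\epsilon_0/(4q)$ and $\rho(c_0)=\rho_0$. Choose a positive $k_1\in K_{\epsilon_0/(4q)}$ such that both $k_1a$ and $(k_0+k_1)a+\tau$ lie in a window, and let $c_1$ be a $k_1$--class. Put $k'=k_0+k_1$, $c=c_0c_1$ and $t'=k'a+\tau$. By Lemma~\ref{product}, $c$ is a $k'$--class with $\|k'\|<\epsilon_0/(2q)$. Since $\rho(c)\le\rho(c_0)$, we have $\rho(c)=\rho_0$. Both $t$ and $t'$ are saturated.

\medskip\noindent
\emph{Step 2: the class $b$ divides $1\in F(\tau)$.} By \eqref{angles} and repeated use of Lemma~\ref{product}, $b^qw$ is an $l$--class. By the same lemma, $c^qb^qw$ is a $(qk'+l)$--class, and
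\[
\|qk'+l\|\le q\|k'\|+\|l\|<\epsilon_0 .
\]
Therefore $\rho(c^qb^qw)\ge\rho_0$. Since $w\cdot F(0)\subset F(qt)$, Proposition~\ref{rank} gives
\begin{equation}\label{chain}
\rho_0\le\rk\bigl((cb)^q\colon F(qt)\to F(qt')\bigr)\le\rk\bigl(cb\colon F(t)\to F(t')\bigr).
\end{equation}

The subspace $I=b\cdot F(t)$ of $F(\tau)=F(0)=H^*(W;\F_p)$ is a graded ideal. The image of the last map in \eqref{chain} is the image of $cI\subset F(k'a)$ under continuation. Hence
\[
\dim cI\ge\rho_0=\dim\bigl(c\cdot F(0)\bigr),
\]
and so $c=cz$ for some $z\in I$. Since $c\ne0$, the element $z$ is not nilpotent. As $W$ is connected, $z$ is a unit. Thus $1\in I$, and there is $v\in F(t)$ with $vb=1\in F(\tau)$.

\medskip\noindent
\emph{Step 3: the value of $D$.} The interval $(ka,ka+a_0)$ contains at most $N$ periods. By \eqref{tau} it contains a closed interval $[s,s+\tau]$ with no period in it. The composition
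\[
F(s)\xrightarrow{\ b\ }F(s-ka)=F(0)\xrightarrow{\ v\ }F(s+\tau)
\]
is the continuation map, which is an isomorphism. The number $s$ is saturated, so $D=\dim F(s)\le\dim F(0)$.

On the other hand, for any $s>0$ and large $i$, inequality \eqref{smithineq} gives $\dim F(s)\ge\dim F(s/p^i)=\dim F(0)$. The theorem follows.
\end{proof}

\section{Finding $\pi_1(M)$}\label{find}

We first translate Theorem~\ref{dimension} into a count of orbits.

\begin{theo}\label{general}
Let $(M,\xi)$ be the boundary of a subcritical Stein domain of dimension $2n\ge4$, with $c_1(\xi)=0$. Let $\alpha$ be a nondegenerate contact form for $\xi$ with finitely many simple closed orbits. Suppose that $m_{n-2}=h_{n-2}$, or that $m_{n-1}=h_{n-1}$, or that $\alpha$ has a definite orbit. Then
\begin{enumerate}
\item[\rm(I)] all closed orbits are contractible;
\item[\rm(II)] $m_j=h_j$ for all $j$;
\item[\rm(III)] $\pi_1(M)$ has no proper subgroup of finite index.
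\end{enumerate}
\end{theo}

\begin{proof}
By Corollary~\ref{definite} there is a definite orbit in all three cases. Fix $t>0$. Choose $p$ so large that Theorem~\ref{dimension} holds, that $H_*(W;\Z)$ has no $p$--torsion, and that $p>t/a_0$. Then every positive number is saturated, and Lemma~\ref{forward}(ii) applies at every period in $(0,t]$.

(I) Suppose that there is a noncontractible orbit, and let $y$ be a shortest one. It is simple, hence good. Take $t$ to be its period. By Lemma~\ref{forward}(ii), $\check y$ is not in the image of $\sigma$, so it has nonzero image in the noncontractible part of $F(t^-)$. But this part is zero, because there is no shorter noncontractible orbit.

(II) Let $m_j(t)$ be the number of good orbits of index $j$ with period in $(0,t]$. By Lemma~\ref{forward}(ii),
\[
0\le\dim F_{j-1}(t)=b_{n+1-j}(W)+m_{j-2}(t)-m_j(t).
\]
Since $m_j(t)=0$ for $j$ sufficiently negative, induction on $j$ and \eqref{hj} give $m_j(t)\le h_j$. This holds for every $t$, so $m_j\le h_j$. The opposite inequality follows from \eqref{morse}.

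(III) Let $W'\to W$ be a connected covering of finite degree $d$. Then $W'$ is a subcritical Stein domain with $c_1=0$. The lift of $\alpha$ is nondegenerate. By (I), each simple orbit lifts to $d$ simple orbits with the same linearized flow. So the lifted form has finitely many simple orbits, one of which is definite, and it has $dm_j$ good orbits of index $j$. Applying (II) and \eqref{hsteps} to $W$ and to $W'$, we get
\[
m_{n+1}-m_{n-1}=1=d\,(m_{n+1}-m_{n-1}).
\]
Hence $d=1$.
\end{proof}

Now let $\alpha$ be as in the Main Theorem, and suppose that it has finitely many simple closed orbits. We are given $m_{n-2}=0$. By \eqref{morse},
\[
h_{n-2}=b_3(W)+b_5(W)+\cdots=0,
\]
so Theorem~\ref{general} applies. By (III), $b_1(W)=0$ as well. Thus $h_j=0$ for $j\equiv n\pmod2$, and (I) and (II) give part (ii).

It remains to exclude fundamental groups with no finite quotients. Suppose that $\pi_1(W)\ne1$. By (III) it is infinite. Let $A=\Q[\pi_1(W)]$. The loop space of the universal cover of $W$ is an $S^1$--equivariant covering of the space of contractible loops in $W$. It defines symplectic homology, and its equivariant versions, with coefficients in $A$. The nonequivariant group vanishes, because it is a unital module over the untwisted one. So the derivation of \eqref{HC} in \cite{BO2} applies and gives isomorphisms of $A$--modules
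\[
SH_j^{+,S^1}(W;A)\cong\bigoplus_{i\ge0}H^{n+1-j+2i}(W;A).
\]
Since $\pi_1(W)$ is infinite, $H^0(W;A)=0$. Hence the modules in degrees $n+1$ and $n-1$ are isomorphic.

We can also compute these modules from the action filtration. Each good orbit contributes one copy of $A$ in the degree of its index, and each bad orbit contributes nothing. By part (ii) all these degrees have the same parity, so the spectral sequence degenerates. Therefore $SH_j^{+,S^1}(W;A)$ is free of rank $m_j$. Tensoring with $\Q$ over $A$ gives $m_{n+1}=m_{n-1}$. This contradicts (II) and \eqref{hsteps}. So $\pi_1(M)=\pi_1(W)=1$, and the Main Theorem is proved.

\begin{cor}\label{sums}
Let $M$ be a contact connected sum of copies of the standard $S^1\times S^{2n-2}$ and of quotients of the standard $S^{2n-1}$ by finite subgroups of $U(n)$ acting freely, where $n\ge2$. Suppose that $\pi_1(M)$ is infinite. Then every nondegenerate contact form on $M$ with no contractible closed orbit of index $n-2$ has infinitely many simple closed orbits.
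\end{cor}

\begin{proof}
The group $\pi_1(M)$ is a free product of finite and infinite cyclic groups, so it has a nontrivial free subgroup of finite index. The corresponding cover is obtained from standard spheres by contact surgeries of index one. It therefore bounds a Stein domain with handles of index $0$ and $1$ only. The lifted form is nondegenerate and has no contractible closed orbit of index $n-2$. By the Main Theorem it has infinitely many simple closed orbits, and so does the form on $M$.
\end{proof}

\begin{rem}
Sections~\ref{floer}--\ref{rigid} use only that $W$ is a connected Liouville domain with $c_1(W)=0$ and vanishing integral symplectic homology, provided that contractibility is understood in $W$. The index hypothesis enters the proof of Theorem~\ref{general} only through the equality $r_{n-2}=0$ in Corollary~\ref{definite}. To remove it one would have to exclude flows with finitely many simple closed orbits, none of which is definite.
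\end{rem}

\end{document}
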